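\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks,linkcolor=black,citecolor=blue]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\fin}{\mathrm{fin}}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Diff}{\mathrm{Diff}}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
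\newtheorem*{remark*}{Remark}

\begin{document}
\title{Unitary modules of vertex operator algebras\\ as representations of conformal nets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that every unitary module of a finitely strongly generated simple unitary vertex operator algebra is locally normal: over each interval of the circle, its smeared fields generate the same von Neumann algebra as in the vacuum module. The proof requires neither rationality nor any analytic assumption on the fields.

As an application, we prove that the category of all representations of the associated conformal net is equivalent to the category of unitary modules. In particular, unitary modules form a braided tensor category, and the sectors of the conformal nets of unitary principal $W$-algebras are exactly their simple unitary modules.
\end{abstract}

\tableofcontents

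\section{Introduction and statement of results}

A \emph{representation} of a conformal net $\cA$ is a Hilbert space with compatible normal actions of the von Neumann algebras $\cA(I)$, one for each interval $I\subset S^1$. When the net comes from a unitary vertex operator algebra $V$, the algebra $\cA_V(I)$ is generated by the fields of $V$, smeared over $I$ and acting in the vacuum module \cite{CKLW18}. The same fields act in any other unitary module $H$, where they satisfy the same algebraic relations. However, the von Neumann algebra which they generate on $H$ is obtained by a different completion, and there is no formal reason why it should be isomorphic to $\cA_V(I)$. When the fields do induce such an isomorphism, the module is called \emph{locally normal}.

In \cite{Hen19}, Henriques presented loop groups and the universal cover of $\Diff_+(S^1)$ as colimits of their local subgroups, and deduced that representations of loop group nets differentiate to modules over affine Lie algebras. He conjectured that this functor is an equivalence, and singled out local normality (``local equivalence'') as the missing ingredient. The question makes sense for every chiral conformal field theory. It asks whether the algebraic and the operator algebraic descriptions of the theory have the same representations.

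We answer it for all vertex operator algebras that are \emph{finitely strongly generated}. This means that every field is a normally ordered polynomial in finitely many fields and their derivatives. The class contains the affine, Heisenberg, lattice and Virasoro algebras, the $W$-algebras obtained by Hamiltonian reduction, and all $C_2$-cofinite algebras \cite{GN03}. Let $\Mod(V)$ be the category of unitary $V$-modules. We allow $L_0$ to have continuous spectrum, so that this category is closed under direct integrals (Definition~\ref{def:module}).

\begin{maintheorem}
Let $V$ be a simple unitary vertex operator algebra which is finitely strongly generated. Then its smeared fields generate a conformal net $\cA_V$, every unitary $V$-module is locally normal, and the resulting functor
\[
\Mod(V)\,\longrightarrow\,\Rep(\cA_V)
\]
is an equivalence of categories.
\end{maintheorem}

The core of the proof is an inequality which compares an arbitrary module with the vacuum. Let $v\in H$ be a unit Virasoro primary vector of weight $h$, and let $x$ be a bounded operator built from fields in the interval $\{z\in S^1:|1-z|<\delta|1+z|\}$. We show that
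\begin{equation}\label{eq:intro}
\big|(1+\delta^2)^{2h}\langle v,xv\rangle-\langle\Omega,x\Omega\rangle\big|\,\le\,2\cdot4^h\,\delta\,\|x\|,
\end{equation}
where the norm is taken on the sum of the vacuum module, $H$, and the conjugate module $\bar H$. To see where this comes from, move the two copies of $v$ from $0$ and $\infty$ to $s$ and $1/s$. The normalized expectation value of $x$ becomes a holomorphic function of $s$. At $s=-1$ the two copies collide, and what remains is the vacuum expectation value. The unitarity of $H$ bounds this function inside the unit circle, and the unitarity of $\bar H$ bounds it outside. The maximum principle and the Schwarz lemma then give \eqref{eq:intro}.

Finite strong generation is only used to produce bounded local operators. It implies that a field of weight $d$, compressed to the states of energy at most $E$, has norm $O(E^d)$ in every unitary module. We call modules with that property \emph{tame}. For any $V$ whose vacuum module is tame, finitely generated or not, we prove that $\Rep(\cA_V)$ is equivalent to the category of tame modules.

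\begin{remark*}
Local normality has so far been obtained family by family, or from rationality. For loop groups see \cite{Was98,TL97,Gui20}; the conjecture of \cite{Hen19} itself is by now known. For the Virasoro algebra it is due to Weiner \cite{Wei17}, after \cite{BSM90,Car04}. The Heisenberg algebra is treated in \cite{MS26b}, and further examples come from subtheories and cosets \cite{CWX,Ten19}. The strongest general result that we know of is \cite{OAI26}, which concerns strongly rational $V$. In that case it gives more than we do, since it also identifies the braided tensor structures. In the opposite direction, Henriques and Tener \cite{HT25} attach a vertex operator algebra to every conformal net, and a module to every representation in which $L_0$ has discrete spectrum and finite dimensional eigenspaces.
\end{remark*}

The second section of the paper contains the energy bounds and the proof of local normality. In the third one, we construct the inverse functor, starting from the colimit theorem of \cite{Hen19}, and draw some consequences.

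\section{Energy bounds and local normality}

Throughout, $V\neq\C$ is a simple unitary vertex operator algebra in the sense of \cite[\S5]{CKLW18}, with vacuum $\Omega$, conformal vector $\nu$, central charge $c$, and PCT operator $\Theta$. Thus $V=\bigoplus_{d\ge0}V_d$, with $V_0=\C\Omega$ and $\dim V_d<\infty$. For $a\in V_d$ we write $\wt a=d$ and
\[
Y(a,z)=\sum_j a_{(j)}z^{-j-1}=\sum_n a_nz^{-n-d}.
\]
For a quasi-primary $a\in V_d$ we put $a^*:=(-1)^d\Theta a$, and call $a$ hermitian if $a^*=a$. `Primary' always refers to the Virasoro algebra. Hilbert spaces are separable, and inner products are linear in the second variable. Intervals are open, non-empty and non-dense arcs of $S^1$.

\subsection{Unitary modules}

Given a self-adjoint operator $L_0\ge0$ on a Hilbert space $H$, let $P_E$ be its spectral projection for $[0,E]$. We set $H^\fin:=\bigcup_EP_EH$, and write $H^\infty$ for the Fr\'echet space of smooth vectors of $L_0$.

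\begin{definition}\label{def:module}
A unitary $V$-module is a Hilbert space $H$ with a self-adjoint operator $L_0\ge0$ and a weak $V$-module structure on $H^\fin$, such that $\nu_0=L_0$ and
\[
\langle a_nu,u'\rangle=\langle u,(a^*)_{-n}u'\rangle
\]
for all quasi-primary $a$ and all $u,u'\in H^\fin$. A morphism is a bounded operator which restricts to a module map between the subspaces $H^\fin$.
\end{definition}

The completion of an ordinary unitary module is an example. We write $H_0$ for the completion of $V$. By the closed graph theorem, the operators $a_nP_E$ are bounded. Since $[L_0,a_n]=-na_n$, the mode $a_n$ shifts the spectral subspaces of $L_0$ by $-n$.

The conjugate Hilbert space $\bar H$ is again a unitary module, with $a_n\bar u:=\overline{(\Theta a)_nu}$. It is the contragredient of $H$, in the sense of \cite[\S5]{FHL93}, for the pairing given by the inner product.

Call $H$ \emph{graded} if the spectrum of $L_0$ lies in a single coset of $\Z$. The unitary $e^{2\pi iL_0}$ commutes with all the $a_nP_E$, and the module axioms amount to countably many identities between these bounded operators. Disintegrating with respect to $e^{2\pi iL_0}$ therefore writes any unitary module as a direct integral of graded ones. As a module over the Virasoro algebra, a graded module is an orthogonal sum of irreducible lowest weight modules.

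Let $\cD$ be the simply connected Virasoro group, denoted $\Diff_+^{\R\times\Z}(S^1)$ in \cite{Hen19}. For a smooth function $f=\sum\hat f_ne^{in\theta}$, put $T(f):=\sum\hat f_nL_n$. By the above decomposition, the following facts from \cite{GW85,TL99,FH05} apply to every unitary module. The operators $T(f)$ act continuously on $H^\infty$, and are essentially self-adjoint for real $f$. There is a unitary representation $U$ of $\cD$, acting continuously on $H^\infty$, such that $U(\exp(f\partial_\theta))=e^{iT(f)}$. If $f>0$, then
\begin{equation}\label{eq:straighten}
U(\gamma)T(f)U(\gamma)^*=\ell^{-1}L_0+\beta(f),
\end{equation}
where
\[
\ell=\int_0^{2\pi}\!\frac{d\theta}{2\pi f},\qquad
\gamma(e^{i\theta})=\exp\Big(\frac i\ell\int_0^\theta\frac{d\theta}f\Big),\qquad
\beta(f)=\frac c{24}\big(\hat f_0-\ell^{-1}\big)-\frac c{48\pi}\int_0^{2\pi}\!\frac{f'^2}f\,d\theta .
\]
Note that $\hat f_0\ge\ell^{-1}$.

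We shall also need changes of coordinate. Write a formal power series $\rho\in t\C[[t]]$ with $\rho'(0)\ne0$ as $\rho'(0)\exp(\sum_{n>0}c_nt^{n+1}\partial_t)\,t$, and put
\[
R(\rho):=\rho'(0)^{L_0}\exp\Big(\sum_{n>0}c_nL_n\Big).
\]
The $c_n$ are polynomials in the ratios $\rho^{(j)}(0)/\rho'(0)$. With the notation $\rho_z(t):=\rho(z+t)-\rho(z)$, Huang's formula \cite{Hua97} is the identity of formal series
\begin{equation}\label{eq:huang}
R(\rho)\,Y(a,z)\,R(\rho)^{-1}=Y\big(R(\rho_z)a,\rho(z)\big).
\end{equation}

\subsection{Energy bounds}

\subsubsection{The global bound}

Let $H$ be a unitary module. For homogeneous $a\in V$, the compression $P_EY(a,1)P_E$ is a finite sum of bounded operators, and we set
\[
N(a,E):=\|P_E\,Y(a,1)\,P_E\|.
\]
This is an increasing function of $E$. It does not change if $1$ is replaced by another point of $S^1$.

\begin{definition}
A unitary module is tame if for every homogeneous $a\in V$ there is a constant $C$ such that $N(a,E)\le CE^{\wt a}$ for all $E\ge1$.
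\end{definition}

\begin{theorem}\label{thm:tame}
If $V$ is finitely strongly generated, then every unitary $V$-module is tame.
\end{theorem}

The theorem rests on three estimates, valid for any $V$. In them, $a$ and $b$ are homogeneous, $E\ge1$, and the constants depend only on $V$, $a$ and $b$. The sums over $j$ are finite.

\begin{lemma}\label{lem:vir}
We have $N(L_{-1}a,E)\le CE\,N(a,E)$ and $N(\nu,E)\le CE^2$.
\end{lemma}

\begin{lemma}\label{lem:product}
For $0<\delta\le1$, we have
\[
N(a_{(-1)}b,E)\le C\delta^{-1}N(a,E+\delta E)\,N(b,E+\delta E)+C\sum_{j\ge0}E^{j+1}N(a_{(j)}b,E).
\]
\end{lemma}

\begin{lemma}\label{lem:gain}
If $a$ is a hermitian primary vector of positive weight, then
\[
N(a,E)^2\le C\sum_{j\ge0}E^{j+1}N(a_{(j)}a,E).
\]
\end{lemma}

The point of the last lemma is that the vectors $a_{(j)}a$ have weight strictly less than $2\wt a$. We first explain how this gain yields the theorem.

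\begin{proof}[Proof of Theorem~\ref{thm:tame}]
Let $d_0$ be the largest weight of a strong generator. Let $S$ be a basis of the real vector space spanned by the hermitian primary vectors of weights $1,\dots,d_0$, consisting of homogeneous vectors. By unitarity, $V$ is spanned by primary vectors together with $L_{-1}V$ and $L_{-2}V=\nu_{(-1)}V$. It follows that $V$ is spanned by $\Omega$, $\nu$, $S$, $L_{-1}V$, and the products $a_{(-1)}b$ with $\wt a,\wt b>0$.

Fix $E\ge1$. For $1\le t\le2$, let $M(t)$ be the least number $M\ge1$ such that $N(a,tE)\le(ME)^{\wt a}$ for all $a\in S$. It is finite. We claim that for every homogeneous $u\in V$ there is a constant $C$, independent of $E$, such that
\begin{equation}\label{eq:induction}
N(u,tE)\le C\,(t'-t)^{-C}\big(M(t')E\big)^{\wt u}\qquad(1\le t<t'\le2).
\end{equation}
We argue by induction on the weight. For $\Omega$, $\nu$, $S$ and $L_{-1}V$, use the definition of $M$ and Lemma~\ref{lem:vir}. For $u=a_{(-1)}b$, apply Lemma~\ref{lem:product} at the energy $tE$, with $(1+\delta)t=(t+t')/2$. All the vectors on its right hand side have smaller weight than $u$, and $\wt(a_{(j)}b)=\wt u-j-1$. This proves \eqref{eq:induction}.

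Now let $a\in S$ have weight $d$. By Lemma~\ref{lem:gain} and \eqref{eq:induction},
\[
N(a,tE)^2\le C\,(t'-t)^{-C}E^{2d}\,M(t')^{2d-1}.
\]
Hence $M(t)\le C(t'-t)^{-C}M(t')^{q}$, where $q:=1-\frac1{2d_0}<1$. Iterating this along $t_i=2-2^{-i}$ gives
\[
\log M(1)\le\sum_{i=0}^{n-1}q^i\big(\log C+C(i+1)\log2\big)+q^n\log M(2).
\]
The last term tends to zero as $n\to\infty$, so $M(1)$ is bounded independently of $E$. Applying this to $2E$ bounds $M(2)$ as well. The theorem now follows from \eqref{eq:induction} with $t=1$ and $t'=2$.
\end{proof}

For a finitely supported function $\sigma$ on $\Z$, put $a[\sigma]:=\sum\sigma(n)a_n$. Let $\|\sigma\|$ be the infimum of the total variations of the measures $\mu$ on $\R$ such that $\sigma(n)=\int e^{-in\theta}d\mu(\theta)$. This norm dominates $\sup|\sigma|$, and is invariant under translations and reflections. As $e^{i\theta L_0}a_ne^{-i\theta L_0}=e^{-in\theta}a_n$, we have
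\begin{equation}\label{eq:multiplier}
\|P_E\,a[\sigma]\,P_E\|\le\|\sigma\|\,N(a,E).
\end{equation}
If $\sigma(n)=\eta(n/E)$, then $\|\sigma\|$ is bounded by a multiple of the Sobolev $H^1$ norm of $\eta$, uniformly in $E$.

\begin{proof}[Proof of Lemma~\ref{lem:vir}]
The first bound follows from $Y(L_{-1}a,1)=[L_0,Y(a,1)]-(\wt a)Y(a,1)$. For the second one, let $f:=\frac1{6E}\sum_{|n|\le E}e^{in\theta}$. Then $|f|\le\frac12$ and $\int f'^2\le CE$. By \eqref{eq:straighten}, we get $L_0\pm T(f)=T(1\pm f)\ge-CE$. So $\|P_ET(f)P_E\|\le CE$. It remains to note that $P_EY(\nu,1)P_E=6E\,P_ET(f)P_E$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:product}]
Let $d=\wt a$. As forms on $H^\fin$, we have
\[
Y(a_{(-1)}b,1)=\sum_{n\le-d}a_nY(b,1)+\sum_{n>-d}Y(b,1)a_n
\]
and $[a_n,Y(b,1)]=\sum_{j\ge0}\binom{n+d-1}jY(a_{(j)}b,1)$. Let $\sigma$ be equal to $1$ on $(-\infty,0]$, equal to $0$ on $[\delta E,\infty)$, and linear in between. Reordering the terms with $-d<n<\delta E$ gives
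\[
Y(a_{(-1)}b,1)=\sum_n\sigma(n)\,a_nY(b,1)+\sum_n(1-\sigma(n))\,Y(b,1)a_n+\sum_{j\ge0}O(E^{j+1})\,Y(a_{(j)}b,1).
\]
Compress this by $P_E$. We have $P_Ea_n=0$ for $n<-E$, and $P_Ea_n=P_Ea_nP_{E+\delta E}$ for $n\le\delta E$. The first sum therefore becomes $P_Ea[\sigma_1]P_{E+\delta E}Y(b,1)P_E$, where $\sigma_1$ agrees with $\sigma$ on $[-E,\infty)$ and falls linearly to zero at $-2E$. Since $\|\sigma_1\|\le C/\delta$, the required bound on this term follows from \eqref{eq:multiplier}. The second sum is handled in the same way, using $a_nP_E=0$ for $n>E$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:gain}]
Let $b$ be hermitian and quasi-primary, and let $\sigma$ be real and supported in $(E,9E]$. The operator $B=b[\sigma]$ satisfies $BP_E=0$, so $\|B^*P_E\|^2=\|P_E[B,B^*]P_E\|$. The commutator is
\[
[B,B^*]=\sum_{j\ge0}\sum_n\binom{n+\wt b-1}j\sigma(n)\,\big(b_{(j)}b\big)[\sigma(n-\,\cdot\,)].
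\]
By \eqref{eq:multiplier}, it follows that
\begin{equation}\label{eq:raising}
\|b[\sigma]^*P_E\|^2\le C\|\sigma\|^2\sum_{j\ge0}E^{j+1}N(b_{(j)}b,E).
\end{equation}

Fix a smooth function $\eta\ge0$, supported in $[3,6]$ and equal to $1$ on $[4,5]$, and put
\[
\tau(n):=\frac{\eta((n-1)/E)-\eta(n/E)}{\sum_m\eta(m/E)}.
\]
Then $\tau$ is supported in $[3E,7E]$, and satisfies $\sum\tau(n)=0$, $\sum n\tau(n)=1$ and $\|\tau\|\le CE^{-2}$. For $b=\nu$, the sum in \eqref{eq:raising} is $O(E^4)$ by Lemma~\ref{lem:vir}. So $\|\nu[\tau]^*P_E\|\le C$.

Let $d=\wt a$. As $a$ is primary, $[L_n,Y(a,1)]=Y(L_{-1}a,1)+(n+1)d\,Y(a,1)$, and therefore $[\nu[\tau],Y(a,1)]=d\,Y(a,1)$. Choose $\sigma$ as above, equal to $1$ on $[2E,8E]$ and with $\|\sigma\|\le C$. Since $\nu[\tau]P_E=0$, we get
\[
d\,P_EY(a,1)P_E=P_E\,\nu[\tau]\,Y(a,1)P_E=P_E\,\nu[\tau]\,a[\sigma]^*P_E .
\]
The last equality holds because $P_EL_na_{-m}P_E=0$ unless $|n-m|\le E$. Thus $N(a,E)\le C\|a[\sigma]^*P_E\|$, and we conclude by \eqref{eq:raising}.
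\end{proof}

\subsubsection{The local bound}

Let $H$ be a tame module. A \emph{test function} is a smooth map $\xi$ from $S^1$ to some $V_{\le d}$. Tameness gives $\|a_nP_E\|\le C(E+|n|)^{\wt a}$, so the smeared field
\[
Y(\xi):=\int_0^{2\pi}Y(\xi(z),z)\,\frac{d\theta}{2\pi}\qquad(z=e^{i\theta})
\]
acts continuously on $H^\infty$. Its formal adjoint is a smeared field with the same support, and smeared fields with disjoint supports commute on $H^\infty$ \cite[\S6]{CKLW18}. For $\gamma\in\cD$, we have
\begin{equation}\label{eq:covariance}
U(\gamma)Y(\xi)U(\gamma)^*=\int_0^{2\pi}Y\big(R(\gamma_z)\xi(z),\gamma(z)\big)\,\frac{d\theta}{2\pi},
\end{equation}
where $\gamma_z$ is formed from the Taylor series of $\gamma$ at $z$. We write the right hand side as $Y(\gamma\xi)$; the test function $\gamma\xi$ has support $\gamma(\supp\xi)$. To check \eqref{eq:covariance}, let $\gamma_t$ be a one-parameter group. The derivative of $U(\gamma_t)^*Y(\gamma_t\xi)U(\gamma_t)$ on $H^\infty$ vanishes because of the relation $[L_n,Y(a,z)]=\sum_j\binom{n+1}jz^{n+1-j}Y(L_{j-1}a,z)$. This suffices, as one-parameter groups generate $\cD$.

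\begin{proposition}\label{prop:local}
Let $f\ge0$ be smooth and supported in an interval, let $\Gamma$ be a compact subset of $\{f>0\}$, and let $k=d+1$. There is a number $\beta$, depending only on $c$ and $f$, such that $K:=1+T(f)-\beta\ge1$, and there is a constant $C$ such that
\begin{align}
|\langle\psi',Y(\xi)\psi\rangle|&\le C\,\|\xi\|_{L^1}\|K^k\psi'\|\,\|K^k\psi\|,\label{eq:form}\\
\|Y(\xi)\psi\|&\le C\,\|\xi\|_{C^k}\|K^{2k}\psi\|\label{eq:operator}
\end{align}
for all $\psi,\psi'\in H^\infty$ and all $\xi:S^1\to V_{\le d}$ supported in $\Gamma$.
\end{proposition}

\begin{proof}
Apply \eqref{eq:straighten} to $f+\varepsilon$, with $\varepsilon>0$ so small that $\ell\ge1$. The operator $K_\varepsilon:=1+T(f+\varepsilon)-\beta(f+\varepsilon)$ equals $U(\gamma)^*(1+L_0/\ell)U(\gamma)$. On $\Gamma$ we have $|\gamma'|\le C/\ell$, and the ratios $\gamma^{(j)}/\gamma'$ are bounded uniformly in $\varepsilon$. So the component of weight $e$ of $R(\gamma_z)\xi(z)$ has norm at most $C\ell^{-e}\|\xi(z)\|$. By tameness, for $y\ge1$,
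\[
\big\|P_{\ell y}\,U(\gamma)Y(\xi)U(\gamma)^*P_{\ell y}\big\|\le C\|\xi\|_{L^1}\sum_{e\le d}\ell^{-e}(\ell y)^e\le C\|\xi\|_{L^1}\,y^d .
\]
Summing over dyadic ranges of $y$ gives \eqref{eq:form} with $K_\varepsilon$ in place of $K$, and with a constant independent of $\varepsilon$. A smooth non-negative function satisfies $f'^2\le Cf$, so $\beta(f+\varepsilon)$ has a finite limit $\beta$. Letting $\varepsilon\to0$ proves $K\ge1$ and \eqref{eq:form}.

The iterated commutators $\mathrm{ad}_K^j\,Y(\xi)$ are smeared fields $Y(\xi_j)$, with $\xi_j:S^1\to V_{\le d}$ supported in $\Gamma$ and $\|\xi_j\|_{L^1}\le C\|\xi\|_{C^j}$. Hence
\[
|\langle K^k\psi',Y(\xi)\psi\rangle|\le\sum_j\binom kj\big|\langle\psi',Y(\xi_j)K^{k-j}\psi\rangle\big|\le C\|\xi\|_{C^k}\|K^k\psi'\|\,\|K^{2k}\psi\|.
\]
The space $H^\infty$ is invariant under $e^{itK}$, and is therefore a core for $K^k$. So the vectors $K^k\psi'$ are dense, and \eqref{eq:operator} follows.
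\end{proof}

Let $\chi$ be a function whose Fourier transform is smooth and compactly supported. The operator $\chi(T(f))=\int\hat\chi(t)e^{itT(f)}dt$ preserves $H^\infty$. By \eqref{eq:operator}, the operator
\begin{equation}\label{eq:generators}
Y(\xi)\,\chi(T(f))\qquad\big(f\ge0,\ \ \supp f\subset I,\ \ \supp\xi\subset\{f>0\}\big)
\end{equation}
is bounded. Let $\cB(I)$ be the unital $*$-algebra generated by the operators \eqref{eq:generators} and the $\chi(T(f))$, and let $\cM(I)$ be its weak closure.

\begin{lemma}\label{lem:algebra}
The algebra $\cM(I)$ is the von Neumann algebra generated by the closures $\overline{Y(\xi)}$ with $\supp\xi\subset I$. The algebras of disjoint intervals commute.
\end{lemma}

\begin{proof}
An operator which commutes with those closures commutes with the generators of $\cB(I)$. Conversely, let $w\in\cM(I)'$ and $\psi\in H^\infty$. Choose $f$ and $\chi$ as above with $\chi(0)=1$, and put $e_n:=\chi(T(f)/n)$. Then $e_n\psi\to\psi$ in $H^\infty$. Therefore $e_nw\psi\to w\psi$, and
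\[
\overline{Y(\xi)}\,e_nw\psi=w\,Y(\xi)e_n\psi\,\longrightarrow\, w\,Y(\xi)\psi.
\]
So $\overline{Y(\xi)}$ is affiliated with $\cM(I)$. For disjoint intervals, the generators commute on $H^\infty$ by locality and \eqref{eq:covariance}. Being bounded, they commute everywhere.
\end{proof}

Suppose that $H_0$ is tame. For $H=H_0$, the lemma says that $V$ is strongly local in the sense of \cite{CKLW18}. By \cite[Thm.\,6.8]{CKLW18}, the algebras $\cM(I)$ on $H_0$ then form a conformal net, which we denote $\cA_V$.

\begin{remark}
Estimating a mode by a commutator, as in \eqref{eq:raising}, goes back to \cite{BSM90}. The idea of turning a sharp global bound into a local one by means of \eqref{eq:straighten}, and of deducing strong locality from it, is due to Carpi, Tanimoto and Weiner \cite{CTW22}. Bounded local operators made of a field and of Virasoro operators are used in \cite{Ten19}. For strongly rational $V$, the existence of the net is proved in \cite{OAI26}.
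\end{remark}

\subsection{Local normality}

\subsubsection{Comparison with the vacuum}

Assume from now on that $H_0$ is tame. Recall that a normal representation of a von Neumann algebra extends to the affiliated closed operators, by polar decomposition. The following property is called strong integrability in \cite{CWX}.

\begin{definition}
A tame module $H$ is locally normal if for every interval $I$ there is a normal representation $\pi_I:\cA_V(I)\to B(H)$ which sends each $\overline{Y(\xi)}$ with $\supp\xi\subset I$ to the corresponding closed operator on $H$.
\end{definition}

The maps $\pi_I$ are then unique and compatible with inclusions, so they form a representation of $\cA_V$.

\begin{theorem}\label{thm:normal}
Every tame module is locally normal.
\end{theorem}

Let $H$ be tame and graded. For the rest of this section, $\cB(I)$ and $\cM(I)$ act on the tame module $H_0\oplus H\oplus\bar H$. Let $v\in H$ be a unit primary vector of weight $h$. The vectors $v(s):=e^{sL_{-1}}v$, $|s|<1$, are smooth, and satisfy $\langle v(s_1),v(s_2)\rangle=(1-\bar s_1s_2)^{-2h}$. For $\mathrm{Re}\,\lambda>0$, we define
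\[
F^v_x(\lambda):=(1-s^2)^{2h}\,\langle v(\bar s),x\,v(s)\rangle,\qquad s=\frac{\lambda-1}{\lambda+1}.
\]
Thus $F^v_x(1)=\langle v,xv\rangle$. For $0<\delta<1$, let $I_\delta:=\{z\in S^1:|1-z|<\delta|1+z|\}$.

\begin{proposition}\label{prop:key}
For every $x\in\cB(I_\delta)$, there is a holomorphic function $F_x$ on the disc $\{|\lambda|<1/\delta\}$ such that
\[
F_x(\lambda)=\begin{cases}F^v_x(\lambda)&\text{if }\mathrm{Re}\,\lambda>0,\\ F^{\bar v}_x(-\lambda)&\text{if }\mathrm{Re}\,\lambda<0,\end{cases}
\qquad\text{and}\qquad F_x(0)=\langle\Omega,x\Omega\rangle .
\]
\end{proposition}

We postpone the proof, and first deduce the theorem.

\begin{proof}[Proof of Theorem~\ref{thm:normal}]
We start with the graded case. We have $|1-s^2|/(1-|s|^2)=|\lambda|/\mathrm{Re}\,\lambda$. The Cauchy--Schwarz inequality in $H$ and in $\bar H$ therefore gives
\[
|F_x(\lambda)|\le\|x\|\,\big(|\lambda|/|\mathrm{Re}\,\lambda|\big)^{2h}.
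\]
Let $1<r<1/\delta$. On the circle $|\lambda|=r$ we have $|1+\lambda^2/r^2|=2|\mathrm{Re}\,\lambda|/r$. So, by a classical device of Carleman, the function $(1+\lambda^2/r^2)^{2h}F_x(\lambda)$ is bounded by $4^h\|x\|$ on that circle, and hence inside it. By the Schwarz lemma, its values at $1$ and at $0$ differ by at most $2\cdot4^h\|x\|/r$. Letting $r\to1/\delta$, we obtain
\begin{equation}\label{eq:comparison}
\big|(1+\delta^2)^{2h}\langle v,xv\rangle-\langle\Omega,x\Omega\rangle\big|\le2\cdot4^h\,\delta\,\|x\| .
\end{equation}
By Kaplansky's density theorem, this holds for all $x\in\cM(I_\delta)$.

Restriction to $H_0$ is a normal surjection $\cM(I)\to\cA_V(I)$. Its kernel is $p_I\cM(I)$ for a central projection $p_I$. These projections increase with $I$, and satisfy $U(\gamma)p_IU(\gamma)^*=p_{\gamma I}$.

We claim that $p_I$ does not depend on $I$. Let $\bar J\subset I$, and let $\psi$ be in the range of $p_J$. The function $t\mapsto(1-p_I)e^{itL_0}\psi$ vanishes for small real $t$. It extends holomorphically to the upper half plane, so it vanishes for all $t$. Hence $p_J\le p_I$ whenever $J$ is shorter than $I$. If $I$ and $J$ have disjoint closures, a M\"obius transformation can make either one shorter than the other, so $p_I=p_J$. Any two intervals are connected by a chain of such pairs, which proves the claim.

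Let $p$ be the common value. Taking $x=p$ in \eqref{eq:comparison} and letting $\delta\to0$, we find $pv=0$. This holds for every primary vector of $H$, and by symmetry for those of $\bar H$. The projection $p$ is central in each $\cM(I)$. It thus commutes with $e^{iT(f)}$ for $f$ supported in an interval, and then for all $f$ by the Trotter formula. As primary vectors generate $H\oplus\bar H$ under these unitaries, $p=0$.

So restriction to $H_0$ is an isomorphism. Let $\pi_I$ be its inverse, followed by restriction to $H$. The closure of $Y(\xi)$ on the direct sum is affiliated with $\cM(I)$, and is the direct sum of the closures. Hence $\pi_I$ has the required property.

A general tame module $H$ is a direct integral of graded tame modules. The representations $\pi_I$ of the fibres form a measurable family on the generators \eqref{eq:generators}, hence on all of $\cA_V(I)$. Their direct integral is a normal representation which sends each generator to the corresponding operator on $H$. By Lemma~\ref{lem:algebra}, the closed fields on $H_0\oplus H$ are affiliated with its graph, which is what we had to show.
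\end{proof}

\subsubsection{Conformal welding}

It remains to prove Proposition~\ref{prop:key}. We do this by computing $F^v_x$ as a correlation function on a sphere.

Let $\ba=(a^1,w_1;\dots;a^n,w_n)$ be a list of vectors of $V$, placed at distinct points of $\C$. For a holomorphic map $\rho$ which is injective near these points, write $\rho\ba$ for the list of the vectors $R(\rho_{w_j})a^j$, placed at $\rho(w_j)$. Let $G^v(\ba)$ be the rational function whose expansion for $|w_1|>\dots>|w_n|$ is
\[
\langle v,Y(a^1,w_1)\cdots Y(a^n,w_n)v\rangle .
\]
Its poles lie at $w_j=0,\infty$ and $w_i=w_j$, and it is invariant under rescalings of $\ba$. Given distinct points $p,q$ of the Riemann sphere $\hat\C$, different from the $w_j$, we may therefore define
\[
\omega^v_{p,q}(\ba):=G^v(\mu\ba),
\]
where $\mu$ is any M\"obius transformation with $\mu(p)=0$ and $\mu(q)=\infty$. By construction, $\omega^v_{gp,gq}(g\ba)=\omega^v_{p,q}(\ba)$ for all M\"obius transformations $g$. For the vacuum vector, $\omega^\Omega_{p,q}=G^\Omega$ for all $p$ and $q$.

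\begin{lemma}\label{lem:collision}
We have $\omega^{\bar v}_{p,q}=\omega^v_{q,p}$. Moreover, $\omega^v_{p,q}(\ba)$ extends holomorphically over $p=q$, where it takes the value $G^\Omega(\ba)$.
\end{lemma}

\begin{proof}
For $\iota(w)=1/w$, we have $R(\iota_w)=e^{wL_1}(-w^{-2})^{L_0}$. So the definition of the contragredient module reads $G^{\bar v}(\ba)=G^v(\iota\ba)$, which is the first claim.

For the second one, we may assume that $p$ and $q$ are finite. Take $\mu(w)=\frac{w-p}{w-q}=1+t\,g(w)$, with $t=q-p$ and $g(w)=\frac1{w-q}$. Write $g\ba=(b^1,y_1;\dots;b^n,y_n)$. Then $\mu\ba$ consists of the vectors $t^{L_0}b^j$ at the points $1+ty_j$. By associativity \cite[\S\S3--4]{FHL93}, the Laurent expansion of the rational function $G^v(\mu\ba)$ at $t=0$ is
\[
\sum_{d\ge0}t^d\,\langle v,Y(u_d,1)v\rangle,
\]
where $u_d$ is the component in $V_d$ of $Y(b^1,y_1)\cdots Y(b^n,y_n)\Omega$, viewed as a rational function of the $y_j$. There are no negative powers of $t$. Since $V_0=\C\Omega$, the constant term is $G^\Omega(g\ba)=G^\Omega(\ba)$.
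\end{proof}

Let $I$ be an interval, let $\gamma\in\cD$ be a product of exponentials of vector fields supported in $I$, and let $U:=U(\gamma)$. By the conformal welding theorem \cite{Kir87}, there are smooth embeddings $\varphi_+$ of $\{|z|\le1\}$ and $\varphi_-$ of $\{|z|\ge1\}\cup\{\infty\}$ onto complementary closed discs in $\hat\C$, holomorphic in the interiors, such that
\[
\varphi_+=\varphi_-\circ\gamma\quad\text{on }S^1,\qquad\varphi_-(\infty)=\infty .
\]
As $\gamma$ is the identity outside $I$, they glue to a univalent map $\varphi$ on the simply connected domain $\Delta:=\hat\C\setminus\bar I$. The function
\[
J(s,s'):=\frac{\varphi'(s)\,\varphi'(s')\,(s-s')^2}{(\varphi(s)-\varphi(s'))^2}
\]
is symmetric, holomorphic and nowhere zero on $\Delta\times\Delta$, and is equal to $1$ on the diagonal. We let $J^h$ be the branch which is also equal to $1$ there.

\begin{lemma}\label{lem:welding}
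There is a constant $\kappa_h(\gamma)\ne0$, depending only on $c$, $h$ and $\gamma$, such that
\begin{multline*}
(1-s/s')^{2h}\,\big\langle v(1/\bar s'),\,U\,Y(a^1,z_1)\cdots Y(a^n,z_n)\,v(s)\big\rangle\\
=\kappa_h(\gamma)\,J(s,s')^h\,\omega^v_{\varphi(s),\varphi(s')}(\varphi\ba)
\end{multline*}
for all $\ba=(a^1,z_1;\dots;a^n,z_n)$ with $|s'|>1>|z_1|>\dots>|z_n|>|s|$.
\end{lemma}

\begin{proof}
Fix $s'$, and put $v':=v(1/\bar s')$. Let $\mu$ be the M\"obius transformation with a pole at $\varphi(s')$ for which $\rho:=\mu\circ\varphi_+$ satisfies $\rho(0)=0$ and $\rho'(0)=1$. We first show that
\begin{equation}\label{eq:functional}
\langle v',Uu\rangle=\kappa\,\langle v,R(\rho)u\rangle\qquad(u\in H^\fin)
\end{equation}
for some $\kappa\neq0$ depending on $s'$.

For a complex vector field $Z=\sum Z_jz^{j+1}\partial_z$ on $S^1$, write $L(Z):=\sum Z_jL_j$. If $Z=Z(z)\partial_z$ extends holomorphically to the unit disc, then
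\begin{equation}\label{eq:ward}
L(Z)\,v(s)=\big(Z(s)\partial_s+hZ'(s)\big)v(s).
\end{equation}
Let $m\ge0$, and let $Z_\pm$ be the pullbacks of $w^{1-m}\partial_w$ along $\mu\circ\varphi_\pm$. The field $Z_-$ is holomorphic outside the unit disc and vanishes at $s'$. By \eqref{eq:ward}, applied to its reflection in $S^1$, the vector $v'$ is an eigenvector of $L(Z_-)^*$. As $\gamma_*Z_+=Z_-$, the operators $UL(Z_+)U^*$ and $L(Z_-)$ differ by a scalar. Finally, $Z_+$ is meromorphic in the disc with a pole at most at $0$, so $L(Z_+)$ preserves $H^\fin$. By \eqref{eq:huang}, the operators $R(\rho)L(Z_+)R(\rho)^{-1}$ and $L_{-m}$ differ by a scalar.

Combining these facts, the non-zero functional $\phi(u):=\langle v',UR(\rho)^{-1}u\rangle$ satisfies $\phi\circ L_{-m}\in\C\phi$ for all $m\ge0$. The relation $[L_0,L_{-m}]=mL_{-m}$ then forces $\phi\circ L_{-m}=0$ for $m>0$. Also, $\phi$ vanishes on the orthogonal complement of the Virasoro submodule generated by $v$, because $U$ and $R(\rho)$ preserve that complement. So $\phi$ is a multiple of $\langle v,\cdot\,\rangle$, which proves \eqref{eq:functional}.

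Now apply \eqref{eq:functional} to the coefficients of the series $Y(a^1,z_1)\cdots Y(a^n,z_n)v(s)$. We use \eqref{eq:huang}, and the identity $R(\rho)v(s)=\rho'(s)^hv(\rho(s))$ obtained by exponentiating \eqref{eq:ward}. Since $L_1v=0$, the result is
\[
\big\langle v',U\,Y(a^1,z_1)\cdots Y(a^n,z_n)\,v(s)\big\rangle=\kappa\,\rho'(s)^h\,\omega^v_{\rho(s),\infty}(\rho\ba)=\kappa\,\rho'(s)^h\,\omega^v_{\varphi(s),\varphi(s')}(\varphi\ba).
\]
This is at first an identity of formal series. Both sides converge in the stated region: the left hand side by the energy bounds, and the right hand side because $\rho$ is univalent in the unit disc.

It remains to treat the scalar factor, that is, the case $n=0$. The derivative $\rho'(s)$ is proportional to $\varphi'(s)/(\varphi(s)-\varphi(s'))^2$, so the quantity
\[
(1-s/s')^{2h}\,\langle v(1/\bar s'),Uv(s)\rangle\,J(s,s')^{-h}
\]
does not depend on $s$. Its complex conjugate is the analogous quantity for $\gamma^{-1}$ at $(1/\bar s',1/\bar s)$, since the welding maps of $\gamma^{-1}$ are the reflections of $\varphi_\mp$, up to a M\"obius transformation. So it does not depend on $s'$ either. Call it $\kappa_h(\gamma)$. It is computed in the irreducible Virasoro module generated by $v$, and thus depends only on $c$, $h$ and $\gamma$.
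\end{proof}

\begin{remark}
Expressions for matrix coefficients of the Virasoro group in terms of welding maps are well known; see for instance \cite{FH19}.
\end{remark}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
Let $I=I_\delta$. When $|\lambda|<1/\delta$, both $s$ and $1/s$ lie in $\Delta$. The substitution $\lambda\mapsto-\lambda$ exchanges them, and they coincide at $\lambda=0$.

We first consider unbounded operators of the form
\begin{equation}\label{eq:monomial}
x=U(\gamma)\,Y(\xi_1)\cdots Y(\xi_n),
\end{equation}
with $\gamma$ as above and $\supp\xi_j\subset I$. Put
\[
\Phi(\lambda;\ba):=\kappa_h(\gamma)\,J(s,1/s)^h\,\omega^v_{\varphi(s),\varphi(1/s)}(\varphi\ba).
\]
Let $\lambda$ range over a relatively compact subset of the disc $\{|\lambda|<1/\delta\}$, and let the $z_j$ be distinct points of the open unit disc, close enough to $I$. By Lemma~\ref{lem:collision}, $\Phi$ is holomorphic in $\lambda$ and the $z_j$. Since $\varphi_+$ is a smooth embedding of the closed disc, it satisfies $|\Phi|\le C\prod_{i<j}|z_i-z_j|^{-m}$ for some $m$.

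Evaluate $\Phi$ at $z_j=e^{i\theta_j-j\varepsilon}$ and $a^j=\xi_j(e^{i\theta_j})$, and average over the $\theta_j$. A holomorphic function of polynomial growth in a wedge has distributional boundary values \cite[Thm.\,3.1.15]{Hor90}. So these averages converge as $\varepsilon\to0$, locally uniformly in $\lambda$. Call the holomorphic limit $F_x$.

For fixed $|s|<1$, the corresponding averages of the vectors $Y(a^1,z_1)\cdots Y(a^n,z_n)v(s)$ converge to $Y(\xi_1)\cdots Y(\xi_n)v(s)$, by the energy bounds. Lemma~\ref{lem:welding} with $s'=1/s$ therefore gives $F_x(\lambda)=F^v_x(\lambda)$ for $\mathrm{Re}\,\lambda>0$. By Lemma~\ref{lem:collision} and the symmetry of $J$, the function $\Phi$ is unchanged when $(v,\lambda)$ is replaced by $(\bar v,-\lambda)$. So $F_x(\lambda)=F^{\bar v}_x(-\lambda)$ for $\mathrm{Re}\,\lambda<0$. Finally, $\Phi(0;\ba)=\kappa_h(\gamma)G^\Omega(\varphi\ba)$. Comparing this with Lemma~\ref{lem:welding} for $\Omega\in H_0$, we get
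\begin{equation}\label{eq:value}
F_x(0)=\frac{\kappa_h(\gamma)}{\kappa_0(\gamma)}\,\langle\Omega,x\Omega\rangle,\qquad\kappa_0(\gamma)=\langle\Omega,U(\gamma)\Omega\rangle\neq0 .
\end{equation}

Next, let $\gamma$ and the $\xi_j$ depend continuously on a parameter in a compact set. The norms $\|(1+L_0)^jv(s)\|$ grow polynomially in $(1-|s|)^{-1}$. So on a circle $|\lambda|=r<1/\delta$ we have $|F_x(\lambda)|\le C|\mathrm{Re}\,\lambda|^{-m}$, for some integer $m$, uniformly in the parameter. In Cauchy's formula
\begin{equation}\label{eq:cauchy}
(1+\lambda^2/r^2)^mF_x(\lambda)=\oint_{|\zeta|=r}(1+\zeta^2/r^2)^m\,F_x(\zeta)\,\frac{d\zeta}{2\pi i(\zeta-\lambda)},
\end{equation}
the integrand is then uniformly bounded. For $\zeta\ne\pm ir$, it is a multiple of a matrix coefficient of $x$. We may therefore integrate \eqref{eq:cauchy} over the parameter.

We use this twice. First, take $\gamma_t=\gamma\exp(tf\partial_\theta)$ with $\supp f\subset I$, and integrate the identity $\frac d{dt}U(\gamma_t)=iU(\gamma_t)T(f)$. By \eqref{eq:cauchy} at $\lambda=0$ and \eqref{eq:value},
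\[
\frac d{dt}\kappa_h(\gamma_t)=F_{iU(\gamma_t)T(f)}(0)=\frac{\kappa_h(\gamma_t)}{\kappa_0(\gamma_t)}\,\frac d{dt}\kappa_0(\gamma_t).
\]
So the ratio $\kappa_h/\kappa_0$ is constant along $\gamma_t$. It equals $1$ at the identity, hence for all $\gamma$. Thus \eqref{eq:value} becomes $F_x(0)=\langle\Omega,x\Omega\rangle$.

Second, let $x$ be a word in the generators of $\cB(I)$ and their adjoints. Write each $\chi(T(f))$ as $\int\hat\chi(t)e^{itT(f)}dt$, and move the unitaries to the left using \eqref{eq:covariance}. This expresses $x$ on $H^\infty$ as an integral of operators \eqref{eq:monomial} over a compact set of parameters. The integral of the corresponding holomorphic functions is holomorphic by \eqref{eq:cauchy}, and has the three required properties.
\end{proof}

\section{Application: representations of conformal nets}

\subsection{The comparison functor}

Let $\Mod^{\mathrm t}(V)\subset\Mod(V)$ be the full subcategory of tame modules. Theorem~\ref{thm:normal} associates a representation of $\cA_V$ to each of its objects. Together with Theorem~\ref{thm:tame}, the next result proves the Main Theorem.

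\begin{theorem}\label{thm:equivalence}
Let $V$ be a simple unitary vertex operator algebra whose vacuum module is tame. Then the above construction is an equivalence of categories
\[
\Mod^{\mathrm t}(V)\,\to\,\Rep(\cA_V).
\]
\end{theorem}

\begin{remark}
The passage from representations to modules is carried out for loop groups in \cite{Hen19}, for the Virasoro algebra in \cite{Car04}, and for representations with discrete $L_0$ and finite dimensional eigenspaces in \cite{HT25}. Using local energy bounds for this purpose is an idea of Carpi and Weiner \cite{CW16}. Intertwiners smoothed by rotations are used in \cite{Gui20}.
\end{remark}

\begin{proof}
A morphism of modules intertwines $L_0$ and the smeared fields, hence the generators of $\cB(I)$, hence the maps $\pi_I$. Conversely, an intertwiner of representations intertwines the closed local fields. By the Trotter formula it intertwines $e^{itL_0}$, and by a partition of unity it intertwines all modes. So we have a fully faithful functor.

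Let $(H,\pi)$ be a representation of $\cA_V$. The group $\cD$ is the colimit, in topological groups, of its subgroups supported in intervals \cite[\S2.2.1]{Hen19}. The operators $\pi_I(U(\gamma))$ therefore assemble to a continuous unitary representation $U$ of $\cD$ on $H$. It makes $\pi$ covariant, as one checks on elements of small support. The generator $L_0$ of rotations is positive \cite{Wei06}. A continuous positive energy representation of $\cD$ is smooth \cite{Zel15}, and is then a direct integral of irreducible lowest weight representations \cite{NS15}. In particular, the operators $T(f)$ act continuously on $H^\infty$, and Lemma~\ref{lem:vir} holds for $\nu$.

\emph{The fields.} Let $\supp\xi\subset I$, and choose $f$ supported in $I$ as in Proposition~\ref{prop:local}. By \eqref{eq:operator}, the operator $\overline{Y(\xi)}K^{-2k}$ is an element of $\cA_V(I)$ of norm at most $C\|\xi\|_{C^k}$. So the closed operator $\pi_I(\overline{Y(\xi)})$ is defined on $H^\infty$, where it equals
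\[
Y^\pi(\xi):=\pi_I\big(\overline{Y(\xi)}K^{-2k}\big)\,K^{2k}.
\]
This is linear in $\xi$ and independent of $I$ and $f$. It extends to all test functions by a partition of unity, and so defines modes $a_n$ on $H^\infty$. They satisfy polynomial energy bounds. By rotation covariance, $a_n$ shifts the energy by $-n$. It follows that the modes preserve $H^\fin$, and that the $Y^\pi(\xi)$ preserve $H^\infty$. The adjointness relations of Definition~\ref{def:module} are inherited from $H_0$. Also, $Y^\pi(\Omega,z)=1$ and $\nu_0=L_0$.

\emph{The module axioms.} By \cite{Li96}, it is enough to check the following for all $a,b\in V$ and all large $m$:
\begin{gather}
(z-w)^m\,[Y^\pi(a,z),Y^\pi(b,w)]=0,\label{eq:locality}\\
\frac1{j!}\,\partial_z^j\Big((z-w)^m\,Y^\pi(a,z)Y^\pi(b,w)\Big)\Big|_{z=w}=Y^\pi(a_{(m-j-1)}b,w)\qquad(j\ge0).\label{eq:products}
\end{gather}
Fix an interval $I$, and an interval $J\supset\bar I$. For a bounded $\cA_V(J)$-linear map $W_0:H_0\to H$ and a smooth function $\eta$ supported close to $0$, put
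\[
W:=\int\eta(t)\,e^{itL_0}W_0\,e^{-itL_0}\,dt .
\]
Then $W$ is $\cA_V(I)$-linear, and both $W$ and $W^*$ send smooth vectors to smooth vectors. So $W^*Y^\pi(\xi)=Y(\xi)W^*$ on $H^\infty$ whenever $\supp\xi\subset I$. Since $\pi_J$ is normal, the ranges of the maps $W_0$ span a dense subspace of $H$. The same is then true of the maps $W$, so the $W^*$ are jointly injective.

Applied to a vector of $H^\infty$, the left hand side of \eqref{eq:locality} is a distribution on $S^1\times S^1$. Its restriction to $I\times I$ is killed by every $W^*$, and so vanishes. The squares $I\times I$ cover the torus, which proves \eqref{eq:locality}.

Now consider $g_{u,u'}(z,w):=(z-w)^m\langle u,Y^\pi(a,z)Y^\pi(b,w)u'\rangle$. For unit vectors $u,u'\in P_EH$, equation \eqref{eq:locality} shows that it is a Laurent polynomial of degree $O(E)$. Its coefficients grow at most polynomially in $E$. Decomposing into ranges of energy, we see that $g_{u,u'}$ is a smooth function on the torus for all $u,u'\in H^\infty$. We also see that the left hand side of \eqref{eq:products} satisfies polynomial energy bounds, and that its matrix coefficients between smooth vectors are the derivatives of $g_{u,u'}$ on the diagonal. The same statements hold in $H_0$. For $u\in H_0^\infty$, we have $g_{Wu,u'}=g_{u,W^*u'}$ on $I\times I$. Since \eqref{eq:products} holds in $H_0$, its two sides, smeared in $I$ and applied to $u'$, have the same image under every $W^*$. They are therefore equal. As $I$ is arbitrary, \eqref{eq:products} follows, and $H$ is a unitary module.

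\emph{Tameness.} (For finitely strongly generated $V$, this step is covered by Theorem~\ref{thm:tame}.) By Lemma~\ref{lem:vir}, it is enough to treat a quasi-primary $a\in V_d$. Take $f$ positive at $z=1$. By \eqref{eq:form}, the element $K^{-2k}\,\overline{Y(\xi)}K^{-2k}$ of $\cA_V(I)$ has norm at most $C\|\xi\|_{L^1}$. Apply $\pi_I$, and let $\xi$ concentrate at $z=1$. This gives
\[
|\langle\psi',Y^\pi(a,1)\psi\rangle|\le C\,\|K^{2k}\psi'\|\,\|K^{2k}\psi\|\qquad(\psi,\psi'\in H^\infty).
\]
Conjugate by the M\"obius transformation of $S^1$ which fixes $\pm1$ and has derivative $1/E$ at $1$, and let $f_E$ be the image of the vector field $f$. We obtain
\[
N(a,E)\le CE^d\,\big\|(1+T(f_E)-\beta)^{2k}P_E\big\|^2 .
\]
Put $D:=1+L_0/E$. The function $f_E$ is supported in an arc of length $O(1/E)$, and its $j$-th derivative is $O(E^{j-1})$. So each $\mathrm{ad}_D^j\,T(f_E)$ has the form $T(g)$ with $\|g\|_{L^1}=O(E^{-2})$. By Lemma~\ref{lem:vir} and a dyadic sum, $\|D^{-3}T(g)D^{-3}\|\le C$. Commuting powers of $D$ as in Proposition~\ref{prop:local} yields $\|D^iT(f_E)\psi\|\le C_i\|D^{i+6}\psi\|$, uniformly in $E$. Hence $\|T(f_E)^jP_E\|$ is bounded for every $j$, and $N(a,E)\le CE^d$.

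By construction, $\pi_I$ sends the generators of $\cB(I)$ to the corresponding operators of the module $H$. So $\pi$ is the representation associated to that module.
\end{proof}

\subsection{Local equivalence, fusion, and sectors}

In this section, $V$ is finitely strongly generated. The algebras $\cA_V(I)$ are type $\mathrm{III}$ factors, so all their non-zero normal representations on separable Hilbert spaces are equivalent. This gives local equivalence in its classical form:

\begin{corollary}
For any two non-zero unitary $V$-modules and any interval $I$, there is a unitary operator between them which intertwines all the closed smeared fields supported in $I$.
\end{corollary}

The representations of any conformal net form a balanced tensor category under Connes fusion \cite{Gui21,MS26a}. Transporting that structure along our equivalence, we get:

\begin{corollary}
The category $\Mod(V)$ is a balanced tensor category with unit object $H_0$.
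\end{corollary}

No cofiniteness condition is imposed on the modules here. We do not compare this tensor product with the ones defined through intertwining operators.

Recall that a \emph{sector} of a net is an isomorphism class of irreducible representations. By the Main Theorem, ordinary simple unitary $V$-modules correspond bijectively to those sectors in which $L_0$ has finite dimensional eigenspaces. There are often no other sectors:

\begin{corollary}\label{cor:sectors}
If the Zhu algebra of $V$ is commutative, then the sectors of $\cA_V$ are in bijection with the isomorphism classes of ordinary simple unitary $V$-modules.
\end{corollary}

\begin{proof}
Let $H$ be an irreducible object of $\Mod(V)$. Its endomorphism $e^{2\pi iL_0}$ is a scalar, so $H$ is graded. On the lowest eigenspace of $L_0$, the zero modes form a commutative $*$-algebra of bounded operators. Orthogonal invariant subspaces of that eigenspace generate orthogonal submodules. The eigenspace is therefore one dimensional. The submodule which it generates is dense, and is spanned by monomials in the negative modes of finitely many strong generators. So all the eigenspaces of $L_0$ are finite dimensional.
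\end{proof}

The corollary applies to every unitary principal $W$-algebra, whose Zhu algebra is a quotient of the centre of an enveloping algebra \cite{Ara07}. For example, the $W_3$-algebra is unitary for all $c\ge2$ \cite{CTW23}, and its net was constructed in \cite{CTW22}. Its unitary lowest weight modules are listed in \cite{CTW23} for $2\le c\le98$. By Corollary~\ref{cor:sectors}, that list is also the complete list of sectors of the net.

We have not been able to remove the finiteness hypothesis from Theorem~\ref{thm:tame}, and we know of no example in which it fails. A positive answer to the following question would extend the Main Theorem to all simple unitary vertex operator algebras:

\begin{question}
Is every simple unitary vertex operator algebra finitely strongly generated?
\end{question}

\begin{thebibliography}{CKLW18}

\bibitem[Ara07]{Ara07} T.~Arakawa, \emph{Representation theory of $W$-algebras}, Invent. Math. \textbf{169} (2007).

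\bibitem[BSM90]{BSM90} D.~Buchholz and H.~Schulz-Mirbach, \emph{Haag duality in conformal quantum field theory}, Rev. Math. Phys. \textbf{2} (1990).

\bibitem[Car04]{Car04} S.~Carpi, \emph{On the representation theory of Virasoro nets}, Comm. Math. Phys. \textbf{244} (2004).

\bibitem[CKLW18]{CKLW18} S.~Carpi, Y.~Kawahigashi, R.~Longo, and M.~Weiner, \emph{From vertex operator algebras to conformal nets and back}, Mem. Amer. Math. Soc. \textbf{254} (2018).

\bibitem[CTW22]{CTW22} S.~Carpi, Y.~Tanimoto, and M.~Weiner, \emph{Local energy bounds and strong locality in chiral CFT}, Comm. Math. Phys. \textbf{390} (2022).

\bibitem[CTW23]{CTW23} S.~Carpi, Y.~Tanimoto, and M.~Weiner, \emph{Unitary representations of the $W_3$-algebra with $c\ge2$}, Transform. Groups \textbf{28} (2023).

\bibitem[CW16]{CW16} S.~Carpi and M.~Weiner, \emph{Local energy bounds and representations of conformal nets}, unpublished, 2016.

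\bibitem[CWX]{CWX} S.~Carpi, M.~Weiner, and F.~Xu, \emph{From vertex operator algebra modules to representations of conformal nets}, unpublished.

\bibitem[FH05]{FH05} C.~Fewster and S.~Hollands, \emph{Quantum energy inequalities in two-dimensional conformal field theory}, Rev. Math. Phys. \textbf{17} (2005).

\bibitem[FH19]{FH19} C.~Fewster and S.~Hollands, \emph{Probability distributions for the stress tensor in conformal field theories}, Lett. Math. Phys. \textbf{109} (2019).

\bibitem[FHL93]{FHL93} I.~Frenkel, Y.-Z.~Huang, and J.~Lepowsky, \emph{On axiomatic approaches to vertex operator algebras and modules}, Mem. Amer. Math. Soc. \textbf{104} (1993).

\bibitem[GN03]{GN03} M.~Gaberdiel and A.~Neitzke, \emph{Rationality, quasirationality and finite $W$-algebras}, Comm. Math. Phys. \textbf{238} (2003).

\bibitem[Gui20]{Gui20} B.~Gui, \emph{Unbounded field operators in categorical extensions of conformal nets}, arXiv:2010.03095.

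\bibitem[Gui21]{Gui21} B.~Gui, \emph{Categorical extensions of conformal nets}, Comm. Math. Phys. \textbf{383} (2021).

\bibitem[GW85]{GW85} R.~Goodman and N.~Wallach, \emph{Projective unitary positive-energy representations of $\Diff(S^1)$}, J. Funct. Anal. \textbf{63} (1985).

\bibitem[Hen19]{Hen19} A.~Henriques, \emph{Loop groups and diffeomorphism groups of the circle as colimits}, Comm. Math. Phys. \textbf{366} (2019), arXiv:1706.08471.

\bibitem[H\"or90]{Hor90} L.~H\"ormander, \emph{The analysis of linear partial differential operators I}, second ed., Springer, 1990.

\bibitem[HT25]{HT25} A.~Henriques and J.~Tener, \emph{Every conformal net has an associated unitary VOA}, preprint, 2025.

\bibitem[Hua97]{Hua97} Y.-Z.~Huang, \emph{Two-dimensional conformal geometry and vertex operator algebras}, Progress in Mathematics, vol.~148, Birkh\"auser, 1997.

\bibitem[Kir87]{Kir87} A.~Kirillov, \emph{K\"ahler structures on $K$-orbits of the group of diffeomorphisms of a circle}, Funct. Anal. Appl. \textbf{21} (1987).

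\bibitem[Li96]{Li96} H.~Li, \emph{Local systems of vertex operators, vertex superalgebras and modules}, J. Pure Appl. Algebra \textbf{109} (1996).

\bibitem[MS26a]{MS26a} A.~Mar\'in-Salvador, \emph{The balanced structure on the category of representations of a conformal net}, arXiv:2605.18446.

\bibitem[MS26b]{MS26b} A.~Mar\'in-Salvador, \emph{The crossed braided tensor category of twisted and untwisted representations of the Heisenberg conformal net}, arXiv:2608.02574.

\bibitem[NS15]{NS15} K.-H.~Neeb and H.~Salmasian, \emph{Classification of positive energy representations of the Virasoro group}, Int. Math. Res. Not. (2015), arXiv:1402.6572.

\bibitem[OAI26]{OAI26} OpenAI, \emph{Strongly rational unitary vertex operator algebras and conformal nets}, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem[Ten19]{Ten19} J.~Tener, \emph{Representation theory in chiral conformal field theory: from fields to observables}, Selecta Math. \textbf{25} (2019).

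\bibitem[TL97]{TL97} V.~Toledano Laredo, \emph{Fusion of positive energy representations of $L\mathrm{Spin}_{2n}$}, Ph.D. thesis, Cambridge, 1997.

\bibitem[TL99]{TL99} V.~Toledano Laredo, \emph{Integrating unitary representations of infinite-dimensional Lie groups}, J. Funct. Anal. \textbf{161} (1999).

\bibitem[Was98]{Was98} A.~Wassermann, \emph{Operator algebras and conformal field theory III}, Invent. Math. \textbf{133} (1998).

\bibitem[Wei06]{Wei06} M.~Weiner, \emph{Conformal covariance and positivity of energy in charged sectors}, Comm. Math. Phys. \textbf{265} (2006).

\bibitem[Wei17]{Wei17} M.~Weiner, \emph{Local equivalence of representations of $\Diff^+(S^1)$ corresponding to different highest weights}, Comm. Math. Phys. \textbf{352} (2017).

\bibitem[Zel15]{Zel15} C.~Zellner, \emph{On the existence of regular vectors}, arXiv:1510.08727.

\end{thebibliography}
\end{document}
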